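\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{bigprop}[bigthm]{Proposition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{setN}{Setting (N)}
\newtheorem*{setK}{Setting (klt)}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\DeclareMathOperator{\DF}{DF}
\DeclareMathOperator{\J}{J}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cL}{\mathcal L}
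\newcommand{\cO}{\mathcal O}
\newcommand{\wX}{\widetilde X}
\newcommand{\hP}{\widehat P}
\newcommand{\hQ}{\widehat Q}
\newcommand{\hB}{\widehat B}
\newcommand{\eps}{\varepsilon}
\newcommand{\gen}{\mathrm{gen}}
\newcommand{\step}[1]{\smallskip\noindent\textbf{#1}}

\title[CscK metrics on arbitrary smoothings]{Constant scalar curvature K\"ahler metrics on arbitrary smoothings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, in any flat polarized family, all smooth fibres near a uniformly K-stable normal fibre carry constant scalar curvature K\"ahler metrics. Neither the special fibre nor the family is assumed to be $\Q$-Gorenstein, so the result covers, for instance, Artin smoothings of quotient singularities. More generally, the optimal constant in uniform K-stability cannot increase under specialization to a normal fibre, and it is Zariski lower semi-continuous in flat families of varieties of klt type. The main point is to control the Donaldson--Futaki invariant by volumes of adjoint divisors, which are semi-continuous in every degeneration.
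\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

A polarized manifold $(X,L)$ which is uniformly K-stable carries a constant scalar curvature K\"ahler (cscK) metric in $c_1(L)$. This form of the Yau--Tian--Donaldson conjecture was proved by Trusiani \cite{Tru}, building on Chen--Cheng \cite{CC} and Li \cite{Li}; variants are due to Boucksom--Jonsson \cite{BJ} and Darvas--Zhang \cite{DZ}. Uniform K-stability is hard to check, but it makes sense on every normal polarized variety. One may therefore try to verify it on a singular degeneration of $X$. This leads to the question of whether stability passes from a singular fibre to its neighbours.

For smooth families with finite automorphism groups, the cscK condition is open in the Euclidean topology \cite{FS,LS} and is very general \cite{Der}. It is known to be Zariski open for anticanonically polarized Fano manifolds \cite{Don,Oda} and for certain polarized surfaces \cite{ZZ}. Across singular fibres, $\Q$-Gorenstein families of Fano varieties are well understood \cite{SSY,BL,BLX}. For general polarizations, Biquard--Rollin \cite{BR} constructed cscK metrics on non-degenerate $\Q$-Gorenstein smoothings of cscK orbifold surfaces. Pan--T\^o--Trusiani \cite{PTT} then showed, in all dimensions, that coercivity of the Mabuchi functional is open in $\Q$-Gorenstein families with klt central fibre.

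These results on singular fibres require the canonical divisor of the total space to be $\Q$-Cartier. This is a serious restriction. Every quotient surface singularity can be smoothed along its Artin component, but only those of class $T$ have a $\Q$-Gorenstein smoothing \cite{KSB}. In a general smoothing the Chern numbers jump, and the fibres have no common adapted volume form with which to define the entropy. In this article we remove the restriction for polarized families.

\subsection*{Smoothings}
Our first result makes no assumption on the singularities beyond normality.

\begin{bigthm}\label{thmA}
Let $\pi:\cX\to S$ be a flat projective morphism of schemes of finite type over $\C$, and let $\cL$ be a relatively ample line bundle. Assume that one fibre $(X_0,L_0)$ is a uniformly K-stable normal variety. Then there is a Zariski open neighbourhood $\Omega$ of $0$ such that every smooth fibre $X_s$ with $s\in\Omega$ admits a cscK metric in $c_1(L_s)$.
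\end{bigthm}

Applied to the Hilbert scheme, the theorem treats all smoothing components through $X_0$ at once, as well as projective families over a disc. It covers every smoothing of a klt Calabi--Yau variety, of a canonically polarized log canonical variety, or of a K-stable $\Q$-Fano variety (Corollary~\ref{cor:KE}). The smooth fibres need not be of the same type as $X_0$: in Section~\ref{sec:example} a Calabi--Yau orbifold with no $\Q$-Gorenstein smoothing gives rise to scalar-flat rational surfaces.

Unlike \cite{PTT}, we do not consider transcendental classes, and we make no claim about convergence of the metrics as $s\to0$.

\subsection*{The stability threshold}
For a normal polarized variety, set
\[
\sigma(X,L):=\inf\frac{\DF(P)}{\J(P)}\in[-\infty,+\infty),
\]
where $P$ runs over the non-trivial normal test configurations (see Section~\ref{sec:prelim}). K-semistability means $\sigma\ge0$, and uniform K-stability means $\sigma>0$. We say that $X$ is \emph{of klt type} if $(X,\Delta)$ is klt for some effective $\Q$-divisor $\Delta$. This does not require $K_X$ to be $\Q$-Cartier.

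\begin{bigthm}\label{thmB}
Let $(\cX,\cL)\to S$ be a flat family of normal polarized varieties, and let $0\in S$.
\begin{enumerate}
\item If $S$ is irreducible, then $\sigma(X_s,L_s)\ge\sigma(X_0,L_0)$ for very general $s\in S$.
\item Let $\Sigma\subset S$ be a constructible set over which all fibres are of klt type, and let $a<\sigma(X_0,L_0)$. Then $\sigma(X_s,L_s)>a$ for all $s\in\Sigma$ in a Zariski neighbourhood of $0$.
\end{enumerate}
\end{bigthm}

In (ii), the point $0$ need not belong to $\Sigma$. Taking $\Sigma=S$ shows that uniform K-stability is Zariski open in every flat family of varieties of klt type; for smooth families this is the openness statement recorded as conjectural in \cite{Der}. Dervan \cite{Der} also allows arbitrary flat families. He shows that the locus of fibres satisfying the stronger condition of uniform arc K-stability is a countable union of countable intersections of constructible sets. That description does not compare a singular fibre with its neighbours.

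\subsection*{Highlights of the proofs}
A test configuration on the generic fibre specializes to a filtration on $X_0$, which is usually not finitely generated. One has to approximate this filtration by test configurations while bounding an intersection number with the canonical class. We replace that number by the volume of an adjoint divisor. In the next statement $n=\dim X$, and $F$ is a fibre of $W\to\PP^1$; the terminology is explained in Section~\ref{sec:prelim}.

\begin{bigprop}\label{propC}
Let $(X,L)$ be a normal polarized variety and $c$ a positive integer. There is a constant $C$ with the following property. Let $P$ be a normalized test configuration on a model $W$ such that $\hP:=P+cF$ is semiample and big, and let $\eps\in(0,1]\cap\Q$. Put $v:=\vol(\hP+\eps K_{W/\PP^1})$. Then there is a normalized test configuration $Q$, on a model $W'$, such that $\hQ:=Q+cF$ satisfies
\[
(n+1)\,\eps\,K_{W'/\PP^1}\cdot\hQ^n\le v-\hP^{n+1}+C\eps^2,
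\qquad \hP^{n+1}\le\hQ^{n+1}\le v+C\eps .
\]
\end{bigprop}

Perturbing a test configuration by a multiple of the discrepancy divisor is the idea behind the log discrepancy models of Darvas--Zhang \cite{DZ}. We combine it with Trusiani's special Fujita approximations \cite{Tru}. The advantage of $v$ is that it is a birational invariant. Like the plurigenera \cite{Nak,Tak}, it can only drop on a component of a special fibre, however singular the family is. This proves Theorem~\ref{thmB}(i).

The second ingredient passes from very general fibres to general ones.

\begin{bigprop}\label{propD}
Consider a flat family of normal polarized varieties over an irreducible base $S$, whose very general fibre is of klt type and has threshold $\sigma_\gen$. If $a<\sigma_\gen$, then $\sigma(X_s,L_s)\ge a$ on a dense Zariski open subset of $S$.
\end{bigprop}

Here we approximate test configurations by multiplier ideals, as in \cite{BBJ}, at a level which is uniform in the family, and then invoke the invariance of log plurigenera \cite{HMX}. Specializing filtrations and approximating them at a bounded level are also the two steps of Blum--Liu's proof in the Fano case \cite{BL}.

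\subsection*{Organization of the article}
Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:adjoint} studies adjoint volumes and proves Proposition~\ref{propC}. Theorem~\ref{thmB}(i) is proved in Section~\ref{sec:special}, and Proposition~\ref{propD} in Section~\ref{sec:bounded}. Section~\ref{sec:appl} completes the proofs of the main theorems and gives applications.

\section{Preliminaries}\label{sec:prelim}

Varieties are irreducible and reduced. We use additive notation for line bundles and usually omit pull-backs. Let $X$ be a normal projective variety of dimension $n\ge1$ with an ample line bundle $L$, and set
\[
N:=n+1,\qquad V:=L^n,\qquad \bar s:=-n\,K_X\cdot L^{n-1}/V .
\]
Since $X$ is normal, $V$ and $\bar s$ are determined by the two leading coefficients of the Hilbert polynomial.

\subsection{Test configurations}
We follow \cite{BHJ}, but work on resolutions. Let $z$ be the coordinate on $\A^1\subset\PP^1$. A \emph{model} is a smooth projective variety $W$ with a $\C^*$-equivariant birational morphism to $X\times\PP^1$ which, over $\PP^1\setminus\{0\}$, is the product of a resolution of $X$ with the identity. We write $F$ for the class of a fibre of $W\to\PP^1$, so that $K_{W/\PP^1}=K_W+2F$. A $\Q$-divisor is \emph{vertical} if it is supported over $z=0$.

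A \emph{test configuration} is a $\Q$-divisor $P=L+D$ on a model, where $D$ is vertical and $P$ is semiample over $\PP^1$. We identify $P$ with its pull-backs to higher models. Taking the ample model over $\PP^1$ gives exactly the compactified normal ample test configurations of $(X,L)$. We have
\begin{equation}\label{eq:DF}
\DF(P)=\frac1V\Big(K_{W/\PP^1}\cdot P^n+\frac{\bar s}{N}P^N\Big),\qquad
\J(P)=\frac1V\Big(P\cdot L^n-\frac1NP^N\Big).
\end{equation}
Both are unchanged by pull-back and by adding a multiple of $F$. Moreover $\J(P)\ge0$, and $P$ is non-trivial exactly when $\J(P)>0$. No $\Q$-Gorenstein hypothesis is needed for these facts.

We call $P$ \emph{normalized} if $D$ has coefficient zero along the strict transform of $X\times\{0\}$. This can be arranged by adding a multiple of $F$. Then $D\le0$ by the negativity lemma, and
\[
e(P):=-P^N=NV\J(P).
\]
For $k$ divisible enough, $\cO_W(kD)$ is then the pull-back of an invariant ideal on $X\times\PP^1$ cosupported over $z=0$. So, given a resolution $\wX\to X$, we can realize $P$ on a model $W\to\wX\times\PP^1$ which is an isomorphism away from $z=0$.

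We write $P\le Q$ if the vertical divisor $Q-P$ is effective.

\begin{lem}\label{lem:int}
Let $P$ and $Q$ be test configurations on the same model.
\begin{enumerate}
\item $N(Q-P)\cdot Q^n\le Q^N-P^N\le N(Q-P)\cdot P^n$.
\item Suppose that $P\le Q$. Then $P^N\le Q^N$. Moreover $\theta\cdot P^n\le\theta\cdot Q^n$ if $\theta$ is nef over $\PP^1$, or if $\theta$ is effective with no vertical component.
\item If $P=L+D$ is normalized, then $|D^j\cdot L^{N-j}|\le2^n e(P)$ for $0\le j\le N$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $Q^N-P^N=\sum_{i=0}^n(Q-P)\cdot Q^i\cdot P^{n-i}$. The terms are non-increasing in $i$ by the Hodge index inequality for vertical divisors \cite[Lem.~6.14]{BHJ}, which gives (i). If $P\le Q$, they are non-negative. The same expansion of $Q^n-P^n$ gives the rest of (ii). For (iii), the numbers $-D\cdot P^i\cdot L^{n-i}$ are non-negative with sum $e(P)$. It remains to expand $D^j=D\cdot(P-L)^{j-1}$ and to note that $L^N=0$.
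\end{proof}

\subsection{Volumes}
We use the following three results.

\begin{thm}\label{thm:vol}
Let $W$ be a smooth projective variety of dimension $N=n+1$.
\begin{enumerate}
\item \textup{(Siu, \cite[Thm.~2.2.15]{Laz})} If $B_1,B_2$ are nef, then $\vol(B_1-B_2)\ge B_1^N-NB_1^n\cdot B_2$.
\item \textup{(\cite[Thm.~A]{BFJ})} If $B$ is nef and big, then $\vol(B+\eps G)=B^N+N\eps\,G\cdot B^n+o(\eps)$ for every $\Q$-divisor $G$.
\item Let $B$ be a big $\Q$-divisor. For $j$ divisible enough, let $W_j\to W$ be a log resolution of the base ideal of $|jB|$. Write $B=B_j+Z_j$ on $W_j$, where $jB_j$ is the moving part and $jZ_j$ the fixed part. Then, along a sequence $j\to\infty$,
\[
Z_j\cdot B_j^n\to0\qquad\text{and}\qquad K_{W_j/W}\cdot B_j^n\to0 .
\]
\end{enumerate}
\end{thm}

The first limit in (iii) is the orthogonality estimate \cite[Thm.~4.1]{BDPP}. The second is Trusiani's theorem that the Fujita approximations given by the base ideals are special \cite[Thm.~B and its proof]{Tru}. Neither number depends on the choice of $W_j$.

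\subsection{Families}
\begin{setN}
The morphism $\pi:\cX\to S$ is flat and projective, $S$ is of finite type over $\C$, the line bundle $\cL$ is relatively ample, and the geometric fibres are normal varieties of dimension $n$.
\end{setN}

The numbers $V$ and $\bar s$ are locally constant on $S$. Suppose that $S$ is a variety. A very general closed fibre is isomorphic to the geometric generic fibre, as a polarized scheme, through an isomorphism of fields $\C\simeq\overline{\C(S)}$ \cite[Lem.~2.1]{Via}. Both $\sigma$ and the property of being of klt type are invariant under such isomorphisms. Hence the very general fibres and the geometric generic fibre have the same threshold, which we denote by $\sigma_\gen$.

\section{Adjoint volumes}\label{sec:adjoint}

\subsection{Semi-continuity}
The following is a version for volumes, with a semiample twist, of the lower semi-continuity of plurigenera \cite{Nak,Tak}. We give a proof since the twist is only a $\Q$-line bundle.

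\begin{prop}\label{prop:lsc}
Let $\cY\to T$ be a projective morphism with connected fibres from a smooth variety onto a smooth affine curve, with generic fibre $\cY_\eta$. Let $M$ be a semiample $\Q$-line bundle such that $M$ and $K_\cY+M$ are big on $\cY_\eta$. If $Y$ is a smooth irreducible component of a closed fibre, then
\[
\vol(K_Y+M|_Y)\le\vol(K_{\cY_\eta}+M|_{\cY_\eta}).
\]
\end{prop}

\begin{proof}
Choose $\Theta\sim_\Q M$ with $(\cY,\Theta)$ klt. By \cite{BCHM}, a $(K_\cY+\Theta)$-MMP with scaling over $T$,
\[
\cY=\cY^0\dashrightarrow\cY^1\dashrightarrow\dots\dashrightarrow\cY^k,
\]
ends with a minimal model. Let $M_i$ be the push-forward of $M$ to the $\Q$-factorial variety $\cY^i$, and put $H_i:=K_{\cY^i}+M_i$. Suppose that $Y$ is not contracted on $\cY^i$. Let $\overline Y_i$ be its transform, with normalization $Y_i$. We claim that
\begin{equation}\label{eq:restrict}
\vol(K_Y+M|_Y)\le\vol(H_i|_{Y_i}).
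\end{equation}

Take a common resolution $p:\mathcal U\to\cY$, $q:\mathcal U\to\cY^i$ on which the transform $Y'$ of $Y$ is smooth, and let $q':Y'\to Y_i$ be the induced birational morphism. As $M$ is nef, the negativity lemma shows that $q^*M_i-p^*M$ is effective and $q$-exceptional. Its support does not contain $Y'$, so $M_i|_{Y_i}-q'_*(M|_{Y'})$ is $\Q$-linearly equivalent to an effective divisor. The same holds for $(K_{\cY^i}+\overline Y_i)|_{Y_i}-K_{Y_i}$, which is the different \cite[\S4.1]{Kol}. It also holds for $-\overline Y_i|_{Y_i}$, because the whole fibre restricts trivially to $Y_i$. Adding up,
\[
H_i|_{Y_i}\sim_\Q q'_*(K_{Y'}+M|_{Y'})+(\text{an effective divisor}).
\]
Thus sections of divisible multiples of $K_Y+M|_Y$ pull back to $Y'$ and push forward injectively to sections of the same multiples of $H_i|_{Y_i}$. This proves \eqref{eq:restrict}.

If $Y$ is contracted by the step starting from $\cY^i$, then $Y_i$ is covered by $H_i$-negative curves, and the right side of \eqref{eq:restrict} is zero. Otherwise $Y$ survives on $\cY^k$, where $H_k$ is nef over $T$. With $d=\dim Y$, we then get
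\[
\vol(H_k|_{Y_k})=H_k^d\cdot\overline Y_k\le H_k^d\cdot(\text{a fibre})=\vol(K_{\cY_\eta}+M|_{\cY_\eta}).\qedhere
\]
\end{proof}

\subsection{Proof of Proposition~\ref{propC}}
Fix a resolution $\wX\to X$ and write $K_{\wX}=H_1-H_2$ with $H_1,H_2$ ample. The constants $C$ below depend only on these choices, $L$ and $c$. The volume $v$ does not depend on the model, so we may assume that $W\to\wX\times\PP^1$ is an isomorphism away from $z=0$. Then $A:=K_{W/\wX\times\PP^1}$ is effective, vertical and exceptional, and $K_{W/\PP^1}=A+K_{\wX}$.

\step{Step 1: construction of $Q$.}
The divisor $B:=\hP+\eps A$ is big. The base ideals of its divisible multiples are $\C^*$-invariant and cosupported over $z=0$. By Theorem~\ref{thm:vol}(iii), there is a model $W'\to W$ on which $B=\hQ+Z$, with $\hQ$ semiample, $Z\ge0$ vertical, and
\begin{equation}\label{eq:special}
Z\cdot\hQ^n\le\eps^2,\qquad K_{W'/W}\cdot\hQ^n\le\eps .
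\end{equation}
Since $\hP$ is semiample, $\hP\le\hQ\le B$. Hence $Q:=\hQ-cF$ is a normalized test configuration, and $\hP^N\le\hQ^N$.

\step{Step 2: the vertical part of the canonical class.}
We have $\eps A=(\hQ-\hP)+Z$. Lemma~\ref{lem:int}(i) and \eqref{eq:special} give
\begin{equation}\label{eq:vert}
N\eps\,(A+K_{W'/W})\cdot\hQ^n\le\hQ^N-\hP^N+2N\eps^2 .
\end{equation}

\step{Step 3: the horizontal part.}
The classes $\hQ$ and $L+cF$ are nef, and $\hQ\le L+cF$. So every intersection number formed from $\hQ$, $H_1$ and $H_2$ lies in $[0,C]$. Since $\hP+\eps K_{W/\PP^1}=\hQ+\eps K_{\wX}+Z$, Theorem~\ref{thm:vol}(i) yields
\begin{equation}\label{eq:hor}
v\ge(\hQ+\eps H_1)^N-N\eps\,(\hQ+\eps H_1)^n\cdot H_2\ge\hQ^N+N\eps\,K_{\wX}\cdot\hQ^n-C\eps^2 .
\end{equation}
In particular $\hQ^N\le v+C\eps$. Finally $K_{W'/\PP^1}=K_{W'/W}+A+K_{\wX}$, so adding \eqref{eq:vert} and \eqref{eq:hor} gives the remaining inequality. \qed

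\section{Specialization to a normal fibre}\label{sec:special}

In this section we prove Theorem~\ref{thmB}(i).

\begin{thm}\label{thm:special}
In Setting \textup{(N)}, assume that $S$ is a variety. Then $\sigma_\gen\ge\sigma(X_0,L_0)$ for every closed point $0\in S$.
\end{thm}

\begin{proof}
We may assume that $\dim S>0$ and $\sigma_0:=\sigma(X_0,L_0)>-\infty$. Let $P=L+D$ be a non-trivial normalized test configuration of the geometric generic fibre. We must show that $\DF(P)\ge\sigma_0\J(P)$.

\step{Step 0: reduction to a curve.}
The configuration $P$ is defined over a finite extension of $\C(S)$. Let $S'$ be the normalization of $S$ in this extension. Then $P$ spreads out, with constant intersection numbers, over a dense open subset of $S'$. Choose a curve meeting this subset and passing through a point over $0$, and normalize it. We may thus replace $S$ by a smooth affine curve $T\ni0$, and assume that $P$ lives on a model $W_k$ of the generic fibre $X_k$, where $k=\C(T)$.

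Fix an integer $c\ge1$ such that $\hP:=P+cF$ is semiample and big, and $D\ge-(c-1)z^{-1}(0)$. Below, $m$ runs over the multiples of a large, divisible integer.

\step{Step 1: the limit linear series.}
Since $D\le0$, the space $\Lambda_m:=H^0(W_k,m\hP)$ is an invariant subspace of $H^0(X_k\times\PP^1,m(L+cF))$. Therefore
\[
\Lambda_m=\bigoplus_{i=0}^{cm}z^i\Lambda_{m,i},\qquad\Lambda_{m,i}\subset H^0(X_k,mL).
\]
We have $\Lambda_{m,0}\neq0$ because $P$ is normalized, and $\Lambda_{m,i}=H^0(X_k,mL)$ for $i\ge(c-1)m$.

Let $\overline\Lambda_m\subset\Lambda_m$ be the $\cO_{T,0}$-module of sections which are regular along $X_0\times\PP^1$, and let $\Lambda^0_m$ be its image under restriction to $X_0\times\PP^1$. This module is saturated, so $\dim_\C\Lambda_m^0=\dim_k\Lambda_m$, weight by weight. Consequently the $\Lambda_m^0$ form an invariant graded linear series of volume $\hP^N$. Each $\Lambda_m^0$ contains $z^iH^0(X_0,mL_0)$ for $(c-1)m\le i\le cm$, and has a non-zero part of weight zero. So it defines a birational map, and its base locus is a proper subset of $X_0\times\{0\}$.

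Resolve the base ideal of $\Lambda_m^0$ on a model $W_m$ of $X_0$, and write its moving part as $m\hP_m$, with $\hP_m=P_m+cF$. Then $P_m$ is a normalized test configuration of $(X_0,L_0)$, and $\hP_m$ is semiample and big. Fujita approximation for birational graded linear series \cite[Thm.~3.5]{LM} gives
\begin{equation}\label{eq:LM}
\hP_m^N\longrightarrow\hP^N .
\end{equation}

\step{Step 2: comparison of adjoint volumes.}
Let $\eps>0$ be rational and so small that $\hP+\eps K_{W_k/\PP^1}$ is big. We claim that, for every $m$,
\begin{equation}\label{eq:compare}
\vol(\hP_m+\eps K_{W_m/\PP^1})\le v(\eps):=\vol(\hP+\eps K_{W_k/\PP^1}).
\end{equation}
After shrinking $T$ around $0$, a basis of $\overline\Lambda_m$ consists of sections on $\cX\times\PP^1$. Let $\cY\to\cX\times\PP^1$ be a resolution on which their base ideal is invertible and the strict transform $Y$ of $X_0\times\PP^1$ is smooth. Write the moving part as $m\mathcal P$. On common resolutions, $\mathcal P|_Y$ agrees with $\hP_m$, and $\mathcal P|_{\cY_\eta}$ agrees with $\hP$. The volume of an adjoint divisor $K+M$ does not change when $M$ is pulled back to a higher smooth model. Hence \eqref{eq:compare} follows from Proposition~\ref{prop:lsc} with $M=\eps^{-1}\mathcal P+2F$.

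\step{Step 3: conclusion.}
By Theorem~\ref{thm:vol}(ii),
\[
v(\eps)=\hP^N+N\eps\,K_{W_k/\PP^1}\cdot\hP^n+o(\eps).
\]
Given $\eps$, use \eqref{eq:LM} to choose $m$ with $\hP_m^N\ge\hP^N-\eps^2$, and apply Proposition~\ref{propC} to $P_m$. Its constant depends only on $(X_0,L_0)$ and $c$. In view of \eqref{eq:compare}, we obtain normalized test configurations $Q_\eps$ of $(X_0,L_0)$, on models $W'_\eps$, such that
\[
K_{W'_\eps/\PP^1}\cdot\hQ_\eps^{\,n}\le K_{W_k/\PP^1}\cdot\hP^n+o(1),\qquad\hQ_\eps^N=\hP^N+o(1)
\]
as $\eps\to0$. The numbers $V$ and $\bar s$ are the same on $X_0$ and $X_k$. Thus \eqref{eq:DF} gives $\DF(Q_\eps)\le\DF(P)+o(1)$ and $\J(Q_\eps)\to\J(P)>0$. Letting $\eps\to0$ in $\DF(Q_\eps)\ge\sigma_0\J(Q_\eps)$ finishes the proof.
\end{proof}

\section{Test configurations of bounded level}\label{sec:bounded}

This section is devoted to Proposition~\ref{propD}. We first show that the threshold of a variety of klt type is almost computed by test configurations built from filtrations of a single space $H^0(X,\ell L)$. We then deform these test configurations.

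\subsection{Preparations}
\begin{setK}
Let $(X,\Delta)$ be klt and $L$ ample, and put $\kappa:=K_X+\Delta$. Fix a log resolution $\wX\to X$, and write $K_{\wX}+\Delta_{\wX}=\kappa$. Fix a very ample $H$ on $\wX$, an integer $m_0\ge1$ such that $jL$ is globally generated for all $j\ge m_0$, and an effective divisor
\[
G\sim m_0L-K_{\wX}-(n+1)H .
\]
Finally, fix an integer $b\ge\max\{1,|\bar s|,G\cdot H^{n-1}\}$ such that $bL\pm\kappa$ are ample on $X$ and the coefficients of $\Delta_{\wX}$ are at most $1-1/b$.
\end{setK}

From now on, models dominate $\wX\times\PP^1$. On a model $W$, the discrepancies of $(X\times\PP^1,\Delta\times\PP^1)$ give a decomposition
\begin{equation}\label{eq:KW}
K_{W/\PP^1}=\kappa+A_W-\Delta_W,
\end{equation}
where $A_W$ is vertical and $\Delta_W$ has no vertical component. Write $\Delta_W=\Delta_W^+-\Delta_W^-$ for its positive and negative parts. We always take $W$ such that $\Delta_W$ and the fibre over $z=0$ together have simple normal crossing support.

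For a vertical prime divisor $E$, let $\alpha(E)$ and $\widetilde\alpha(E)$ be its coefficients in $A_W$ and in $K_{W/\wX\times\PP^1}$. Both vanish on the strict transform of $X\times\{0\}$, and $\widetilde\alpha(E)\ge1$ for every other $E$.

\begin{lem}\label{lem:disc}
We have $\widetilde\alpha(E)\le b\,\alpha(E)$ and $\ord_EG\le b\,\widetilde\alpha(E)$. In particular $A_W\ge0$. If $\mu:W'\to W$ is a higher model, then $A_{W'}-\mu^*A_W$ is effective and $\mu$-exceptional.
\end{lem}

\begin{proof}
If $(\wX,\Theta)$ is log canonical, so is $(\wX\times\PP^1,\Theta\times\PP^1+\wX\times\{0\})$. Since $\ord_Ez\ge1$, this gives $\ord_E\Theta\le\widetilde\alpha(E)$. We may take $\Theta=G/b$, whose multiplicities are at most one. We may also take for $\Theta$ the reduced support of $\Delta_{\wX}$, and then
\[
\alpha(E)=\widetilde\alpha(E)-\ord_E\Delta_{\wX}\ge\widetilde\alpha(E)/b .
\]
The coefficients of $A_{W'}-\mu^*A_W$ are the discrepancies of the vertical divisors of $W'$ with respect to $(W,\Delta_W)$. They are non-negative by the same argument, because $(W,\Delta_W^++z^{-1}(0)_{\mathrm{red}})$ is log canonical.
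\end{proof}

Fix a rational number $r$ and integers $m,\ell$ with
\begin{equation}\label{eq:param}
0<r\le\frac1{2b},\qquad m\ge\frac{2(m_0+b^2)}{r^4},\qquad\ell:=m+m_0 .
\end{equation}

\begin{defn}\label{def:datum}
A \emph{datum} is a pair $\mathbf u=(U_\bullet,c)$, where $c\ge1$ is an integer and
\[
0\ne U_0\subset U_1\subset\dots\subset U_{c-1}=H^0(X,\ell L)
\]
are linear subspaces. Let $\mathfrak b(U_i)$ be the base ideal of $U_i$, and set $\mathfrak a:=\sum_iz^i\,\mathfrak b(U_i)$. On a model where $\mathfrak a\cdot\cO_W=\cO_W(-Z)$, define
\[
\psi:=L-\frac{1-r^2}{m}Z,\qquad B:=\psi+r^3A_W .
\]
A hat denotes the addition of $cF$. By Lemma~\ref{lem:disc}, the spaces $H^0(W,j\hB)$, for $j$ divisible, do not depend on $W$. We call $j\mapsto h^0(W,j\hB)$ the \emph{Hilbert function} of $\mathbf u$.
\end{defn}

\begin{lem}\label{lem:adjoint}
Let $\mathbf u$ be a datum.
\begin{enumerate}
\item The divisor $M:=r^{-3}\widehat\psi-\kappa+2F$ is semiample and big, and for $j$ divisible
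\[
H^0(W,j\hB)=H^0\big(W,jr^3(K_W+\Delta_W^++M)\big).
\]
\item On a sufficiently high model, $B=Q+Z'$, where $Q=Q(\mathbf u)$ is a normalized test configuration and $j\hQ$ is the moving part of $|j\hB|$ for all $j$ divisible enough. Moreover $Z'\cdot Q^n=0$.
\item The numbers $\DF(Q)$ and $\J(Q)$ are determined by $V$, $\bar s$, $c$ and the Hilbert function of $\mathbf u$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The divisor $\ell L-Z+(c-1)F$ is base point free. By \eqref{eq:param}, we have $1-(1-r^2)\ell/m\ge r^2/2$, so $\widehat\psi-\frac{r^2}2L-F$ is semiample. As $\frac1{2r}L-\kappa$ is ample on $X$, it follows that $M$ is semiample and big. By \eqref{eq:KW},
\[
r^3(K_W+\Delta_W^++M)=\hB+r^3\Delta_W^- .
\]
The divisors $Z$, $A_W$ and $\Delta_W^-$ are exceptional over $X\times\PP^1$. By normality, a section of $j(\hB+r^3\Delta_W^-)$ is therefore a regular section of $j(L+cF)$ on $X\times\PP^1$. It has no pole along $\Delta_W^-$, so it is a section of $j\hB$.

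(ii) For a general $\Theta\sim_\Q M$, the pair $(W,\Delta_W^++\Theta)$ is klt. By (i) and \cite[Cor.~1.1.2]{BCHM}, the section ring of $\hB$ is finitely generated. This gives the decomposition $\hB=\hQ+Z'$. Since $\widehat\psi$ is semiample, $\psi\le Q\le B$, so $Q$ is a normalized test configuration. The function $t\mapsto\vol(\hQ+tZ')$ is constant on $[0,1]$, and Theorem~\ref{thm:vol}(ii) gives $Z'\cdot Q^n=Z'\cdot\hQ^n=0$.

(iii) The Riemann--Roch theorem on the ample model of $\hQ$, which is normal, gives
\[
h^0(W,j\hB)=\frac{\hQ^N}{N!}\,j^N-\frac{K_W\cdot\hQ^n}{2\,n!}\,j^n+O(j^{n-1}).
\]
We conclude by \eqref{eq:DF}, using $F\cdot\hQ^n=V$ and $\hQ\cdot L^n=cV$.
\end{proof}

\subsection{Uniform approximation}

\begin{prop}\label{prop:approx}
In Setting \textup{(klt)}, let $a\in\mathbb R$. There is a constant $C=C(n,b,a)$ such that, for all $r,m$ as in \eqref{eq:param}, the following holds. For every normalized test configuration $P$ with $\DF(P)\le a\J(P)$, there is a datum $\mathbf u$ such that $Q=Q(\mathbf u)$ satisfies
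\[
\DF(Q)\le\DF(P)+Cr\J(P),\qquad|\J(Q)-\J(P)|\le Cr\J(P).
\]
\end{prop}

\begin{proof}
Write $P=L+D$ and $e=e(P)$. We work on one sufficiently high model $W$ and put $A=A_W$. Constants $C$ depend only on $n$, $b$ and $a$.

\step{Step 0: a bound for the discrepancy term.}
Let $\Delta'$ be the strict transform of $\Delta\times\PP^1$. Any other component of $\Delta_W$ dominates $\PP^1$, and $L$ has Iitaka dimension at most $n-2$ on its general fibre. So it has zero intersection with $R^n$ for every test configuration $R$. By \eqref{eq:DF} and \eqref{eq:KW},
\begin{equation}\label{eq:split}
V\DF(R)=A\cdot R^n+\kappa\cdot R^n-\Delta'\cdot R^n+\frac{\bar s}NR^N .
\end{equation}
Lemma~\ref{lem:int}(ii), applied to $bL\pm\kappa$ and to $\Delta'$, shows that for $R\le R'$
\begin{equation}\label{eq:mono}
|\kappa\cdot(R'^n-R^n)|\le b\,L\cdot(R'^n-R^n),\qquad\Delta'\cdot R^n\le\Delta'\cdot R'^n .
\end{equation}
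Taking $R=P$ and $R'=L$ gives $|\kappa\cdot P^n|\le Ce$ and $\Delta'\cdot P^n\le0$. Hence
\begin{equation}\label{eq:h}
0\le h:=A\cdot P^n\le Ce .
\end{equation}

\step{Step 1: choice of the datum.}
For $k$ divisible, let $\mathfrak c$ be the ideal on $\wX\times\A^1$ obtained by pushing forward $\cO_W(kD)$, and consider the multiplier ideal $\mathcal J:=\mathcal J(\mathfrak c^{m/k})$. Let $E$ be a vertical prime divisor, with coefficient $-d_E$ in $D$. Then
\begin{equation}\label{eq:mult}
md_E-2\widetilde\alpha(E)\le\ord_E\mathcal J\le md_E .
\end{equation}
The upper bound follows from subadditivity \cite[Thm.~9.5.20]{Laz}, which gives $\mathfrak c^m\subset\mathcal J(\mathfrak c^m)\subset\mathcal J^k$. The lower bound follows from $\ord_E\mathcal J>md_E-\widetilde\alpha(E)-1$ if $\widetilde\alpha(E)\ge1$, and is trivial for the remaining divisor.

The ideal $\mathcal J$ is invariant and contains a power of $z$. So
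\[
H^0(\wX\times\A^1,\ell L\otimes\mathcal J)=\bigoplus_{i\ge0}z^iU_i
\]
for an increasing chain $U_i\subset H^0(X,\ell L)$ which eventually fills the whole space. Since $P$ is nef over $\A^1$, Nadel vanishing and Castelnuovo--Mumford regularity show that $(K_{\wX}+(n+1)H+mL)\otimes\mathcal J$ is globally generated on $\wX\times\A^1$ (cf.\ \cite[Prop.~9.4.26]{Laz}). Thus the ideal $\mathfrak a$ of Definition~\ref{def:datum} satisfies
\[
\mathcal J\cdot\cO(-G)\subset\mathfrak a\cdot\cO_{\wX\times\A^1}\subset\mathcal J .
\]
Together with \eqref{eq:mult} and Lemma~\ref{lem:disc}, this gives $-2b^2A\le Z+mD\le2b^2A$. In particular $U_0\neq0$.

Set $P_1:=L+(1-r^2)D=(1-r^2)P+r^2L$. By \eqref{eq:param},
\begin{equation}\label{eq:sandwich}
P_1+(r^3-r^4)A\le B\le P_1+(r^3+r^4)A .
\end{equation}
Choose $c$ so large that $\mathbf u=(U_\bullet,c)$ is a datum and $P_1+cF$ is semiample. Then $Q=Q(\mathbf u)$ satisfies $P\le P_1\le Q\le B$.

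\step{Step 2: the energy.}
Lemma~\ref{lem:int}(i) and \eqref{eq:sandwich} give
\[
Q^N-P^N\le N(B-P)\cdot P^n\le N(P_1-P)\cdot P^n+N(r^3+r^4)h .
\]
Expanding $P_1=P-r^2D$ and using Lemma~\ref{lem:int}(iii), we get
\[
P_1^N-P^N\ge N(P_1-P)\cdot P^n-Cr^4e .
\]
Subtracting, and using \eqref{eq:h},
\begin{equation}\label{eq:energy}
0\le Q^N-P_1^N\le Nr^3h+Cr^4e\le Cr^3e .
\end{equation}
Since $0\le P_1^N-P^N\le Cr^2e$, we obtain $0\le Q^N-P^N\le Cr^2e$. This proves the estimate for $\J$.

\step{Step 3: the discrepancy term.}
By \eqref{eq:sandwich}, Lemma~\ref{lem:adjoint}(ii) and Lemma~\ref{lem:int}(i),
\[
N(r^3-r^4)\,A\cdot Q^n\le N(B-P_1)\cdot Q^n=N(Q-P_1)\cdot Q^n\le Q^N-P_1^N .
\]
With \eqref{eq:energy} and \eqref{eq:h}, this gives $A\cdot Q^n\le h+Cre$.

\step{Step 4: the remaining terms.}
The class $P_1-r^2L$ is nef over $\PP^1$, and $P_1\le Q$. Therefore
\[
r^2L\cdot(Q^n-P_1^n)\le P_1\cdot(Q^n-P_1^n)\le Q^N-P_1^N\le Cr^3e .
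\]
Also $L\cdot(P_1^n-P^n)\le Cr^2e$ by Lemma~\ref{lem:int}(iii). Now \eqref{eq:mono} yields
\[
|\kappa\cdot(Q^n-P^n)|\le Cre,\qquad-\Delta'\cdot Q^n\le-\Delta'\cdot P^n .
\]
Inserting Steps 2--4 into \eqref{eq:split} gives $V\DF(Q)\le V\DF(P)+Cre$, as required.
\end{proof}

\subsection{Proof of Proposition~\ref{propD}}
We use the invariance of log plurigenera in the following form \cite[Thm.~1.8(1)]{HMX}. Let $\mathcal W\to\Phi$ be a projective morphism of smooth varieties, and let $(\mathcal W,\Xi)$ be a klt pair with simple normal crossings over $\Phi$, with $\Xi$ big over $\Phi$. Then $h^0(j(K_{\mathcal W_t}+\Xi_t))$ is independent of $t\in\Phi$ whenever $j\Xi$ is integral.

\step{Step 0: reductions.}
We may assume that $S$ is reduced. The geometric generic fibre is of klt type, so we can make the choices of Setting (klt) on it. It suffices to prove the statement after replacing $S$ by an \'etale cover of a dense open subset. We may thus assume that these choices spread out over $S$, so that all fibres satisfy Setting (klt) with the same $b$ and $m_0$.

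Let $C$ be the constant of Proposition~\ref{prop:approx}. Choose $r,m$ as in \eqref{eq:param} with
\begin{equation}\label{eq:r}
Cr<1,\qquad a+Cr<\sigma_\gen-Cr|\sigma_\gen| .
\end{equation}
Shrinking $S$, we may assume that $\pi_*(\ell\cL)$ is locally free, of rank $d$, and commutes with base change.

\step{Step 1: finitely many families of flags.}
Let $\Phi\to S$ be the bundle of complete flags $\Pi_1\subset\dots\subset\Pi_d$ in $\pi_*(\ell\cL)$. Every datum on a fibre comes from a point of $\Phi$ and integers $0=w_1\le\dots\le w_d<c$, by letting $U_i$ be the largest $\Pi_j$ with $w_j\le i$. Its ideal is $\mathfrak a=\sum_jz^{w_j}\mathfrak b(\Pi_j)$.

By resolution over generic points and Noetherian induction, $\Phi$ is a finite union of smooth locally closed subvarieties $\Phi_i$ over which there is a simultaneous log resolution of the pairs $(\wX_s,\Delta_{\wX_s})$ and of the ideals $\mathfrak b(\Pi_1),\dots,\mathfrak b(\Pi_d)$. Let $\Omega\subset S$ be the complement of the closures of the images of those $\Phi_i$ which do not dominate $S$. It is dense and open, and does not depend on the weights or on $c$.

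\step{Step 2: deformation of a datum.}
Fix $\Phi_i$, the weights $w_j$ and $c$. On the product of the simultaneous resolution with $\PP^1$, the ideal $\mathfrak a$ is monomial with respect to a relative simple normal crossing divisor. It becomes invertible after blowing up strata \cite{Gow}, and these blow-ups preserve simple normal crossings over the base. We obtain a smooth family of models $\mathcal W\to\Phi_i$ over the whole of $\Phi_i$.

The divisors $\Delta_W^+$ and $M$ of Lemma~\ref{lem:adjoint} are restrictions of divisors $\Delta_{\mathcal W}^+$ and $\mathcal M$ on $\mathcal W$, and $\mathcal M$ is relatively semiample and big. Near any given point of $\Phi_i$, choose a general $\Theta\sim_\Q\mathcal M$ such that $(\mathcal W,\Delta_{\mathcal W}^++\Theta)$ is klt and has simple normal crossings over the base. By Lemma~\ref{lem:adjoint}(i) and the invariance of log plurigenera, the Hilbert function of the datum is locally constant, for $j$ divisible enough. By Lemma~\ref{lem:adjoint}(iii), $\DF(Q(\mathbf u))$ and $\J(Q(\mathbf u))$ are constant along $\Phi_i$.

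If $s\in\Omega$, every flag over $s$ lies in some $\Phi_i$ which dominates $S$, and which therefore has a point over a very general point of $S$. Hence
\begin{equation}\label{eq:transfer}
\DF(Q(\mathbf u))\ge\sigma_\gen\J(Q(\mathbf u))
\end{equation}
for every datum $\mathbf u$ on $X_s$.

\step{Step 3: conclusion.}
Suppose that $s\in\Omega$ and that $P$ is a non-trivial normalized test configuration of $X_s$ with $\DF(P)\le a\J(P)$. Proposition~\ref{prop:approx} and \eqref{eq:transfer} give
\[
(a+Cr)\J(P)\ge\DF(Q)\ge\sigma_\gen\J(Q)\ge(\sigma_\gen-Cr|\sigma_\gen|)\J(P),
\]
which contradicts \eqref{eq:r}. So $\sigma(X_s,L_s)\ge a$ on $\Omega$. \qed

\section{Geometric applications}\label{sec:appl}

\subsection{Semi-continuity of the threshold}

\begin{proof}[Proof of Theorem~\ref{thmB}]
Part (i) is Theorem~\ref{thm:special}. For (ii), set
\[
\Sigma_a:=\{s\in\Sigma\mid\sigma(X_s,L_s)\le a\},
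\]
and suppose that $0$ lies in its Zariski closure. Let $S'$ be an irreducible component of this closure containing $0$. Then $\Sigma_a\cap S'$ is dense in $S'$. The constructible set $\Sigma$ therefore contains a dense open subset of $S'$, so the very general fibre over $S'$ is of klt type. By (i), its threshold is larger than $a$. Proposition~\ref{propD} now gives a dense open subset of $S'$ on which $\sigma>a$. This contradicts the density of $\Sigma_a\cap S'$.
\end{proof}

\begin{cor}\label{cor:hilb}
\begin{enumerate}
\item A polarized variety with a flat degeneration to a K-semistable normal polarized variety is K-semistable.
\item The uniformly K-stable surfaces with quotient singularities form a Zariski open subset of the Hilbert scheme of any projective space.
\end{enumerate}
\end{cor}

\begin{proof}
The first statement is Theorem~\ref{thmB}(i) for a family over a curve whose fibres away from $0$ are all isomorphic. For the second, normal surfaces with quotient singularities are klt, and they form an open subset of the Hilbert scheme by \cite{EV}. Apply Theorem~\ref{thmB}(ii) with $a=0$ and with $\Sigma=S$ equal to this subset.
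\end{proof}

\subsection{Existence of cscK metrics}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Being a normal variety is an open condition on the geometric fibres of a flat projective morphism. After shrinking $S$, we are thus in Setting (N). Apply Theorem~\ref{thmB}(ii) with $a=0$, taking for $\Sigma$ the open set of smooth fibres. It shows that every smooth fibre over a neighbourhood of $0$ is uniformly K-stable. Such a polarized manifold admits a cscK metric by \cite[Thm.~A and Cor.~A]{Tru} together with \cite{Li,CC}.
\end{proof}

\begin{cor}\label{cor:KE}
Let $(X_0,L_0)$ be a normal polarized variety of one of the following types:
\begin{enumerate}
\item $X_0$ is klt and $K_{X_0}\equiv0$;
\item $X_0$ is log canonical and $L_0$ is a positive multiple of $K_{X_0}$;
\item $X_0$ is a K-stable $\Q$-Fano variety and $L_0$ is a positive multiple of $-K_{X_0}$.
\end{enumerate}
Then, in any flat polarized deformation of $(X_0,L_0)$, all nearby smooth fibres admit cscK metrics.
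\end{cor}

\begin{proof}
The variety $(X_0,L_0)$ is uniformly K-stable, by \cite[\S9]{BHJ} in the first two cases and by \cite{LXZ} in the third.
\end{proof}

\subsection{A smoothing which is not $\Q$-Gorenstein}\label{sec:example}
The nine lines
\[
(x_0^3-x_1^3)(x_1^3-x_2^3)(x_2^3-x_0^3)=0
\]
in $\PP^2$ meet in twelve triple points, four on each line. Let $Y$ be the blow-up of these points, with line class $H$ and exceptional curves $E_j$. The strict transforms $C_i$ of the lines are disjoint $(-3)$-curves, and $\sum C_i\sim-3K_Y$. The class
\[
L:=4H-\sum E_j\sim_\Q H+\frac13\sum C_i
\]
has square $4$, has degree zero on each $C_i$, and is positive on all other curves. Contracting the $C_i$ gives a klt surface $X_0$ with $K_{X_0}\equiv0$ and nine points of type $\frac13(1,1)$, on which $L$ descends to an ample line bundle $L_0$. These singularities are not of class $T$, so $X_0$ has no $\Q$-Gorenstein smoothing.

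Now move the twelve points, along a curve, into general position. On the general blow-up $Y_t$, the class $L$ is ample \cite{Kuc}. Since $X_0$ has rational singularities, $H^1(Y,kL)=H^1(X_0,kL_0)=0$ for $k\gg0$. So the sections of $kL$ extend to the family and define a flat polarized smoothing of $X_0$ with general fibre $Y_t$. Along it, $K^2$ jumps from $0$ to $-3$. By Corollary~\ref{cor:KE}, the class $4H-\sum E_j$ on the general $Y_t$ contains a cscK metric. This metric is scalar-flat, because $K_{Y_t}\cdot L=0$.

\end{document}
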